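\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\x{\mathbf x}
\def\y{\mathbf y}
\def\Sym{\mathfrak S_4}

\begin{document}

\title[Freely permuted tuples on surfaces]{Freely permuted tuples on surfaces, Kazhdan groups and indecomposable continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Area-preserving homeomorphism, property (T), discrete spectrum, topological entropy, IE-tuple, indecomposable continuum}
\subjclass[2020]{Primary 37E30, 37C85; Secondary 22D55, 37B40, 37B45, 54F15}

\begin{abstract}
In \cite{Ka}, Kato showed that a positive entropy homeomorphism of a graph-like continuum arranges certain tuples of points along chains in every possible order, and he deduced indecomposability from this. In this paper we carry the idea over to surfaces. The order of a chain is replaced by a cross-ratio of four points.

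Our main result is Theorem 3.3. If a Kazhdan group acts on a compact surface by homeomorphisms, with finite image in the mapping class group, then every ergodic invariant probability measure has discrete spectrum. No differentiability is assumed. Consequently, every Kazhdan group of area-preserving homeomorphisms of the sphere, the disc or the torus is residually finite. Also, there is a finitely presented torsion-free group which has no faithful action by area-preserving homeomorphisms on any compact surface.

By the same idea we prove that if a homeomorphism of the sphere has positive entropy on an invariant continuum $X$, and $X$ has finitely many complementary domains or is the boundary of a domain, then $X$ contains an indecomposable continuum.
\end{abstract}

\maketitle

\section{Introduction}

The topology of a space of low dimension restricts the dynamics which the space can carry. In dimension one the restriction usually comes from a linear or cyclic order. On surfaces it usually comes from derivatives, and much less is known for homeomorphisms. We study two problems of this kind.

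The first problem concerns groups. In \cite{Zi}, Zimmer proved discrete spectrum theorems for smooth volume-preserving actions of Kazhdan groups. In \cite{FS}, Fisher and Silberman used this approach to find groups with no nontrivial smooth volume-preserving action on a compact manifold. Polterovich \cite{Po}, Franks and Handel \cite{FH}, and Brown, Fisher and Hurtado \cite{BFH} proved finiteness theorems for differentiable actions of higher rank lattices on surfaces. For homeomorphisms, the classical obstruction to an action is the presence of large finite subgroups. Left-orderability gives no obstruction, even for the disc with fixed boundary, by a theorem of Hyde \cite{Hy}. It is a well-known problem to find a finitely generated \emph{torsion-free} group which cannot act faithfully on a given surface by homeomorphisms (see \cite{MT} for background). We consider it in the measure-preserving setting of Zimmer.

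\medskip
\noindent{\bf Problem A.} Is there a finitely generated torsion-free group which has no faithful action by area-preserving homeomorphisms on the sphere, on the disc, or on some other compact surface?
\medskip

The second problem concerns continua. Extending results of Barge and Diamond \cite{BD} and of Mouron \cite{Mo}, Darji and Kato \cite{DK} proved that a $G$-like continuum, where $G$ is a graph, contains an indecomposable continuum if it admits a homeomorphism with positive entropy. For general continua, positive entropy implies that the continuum is non-Suslinian \cite{NS}. The Cantor fan shows that it need not contain an indecomposable continuum, even if it is a nonseparating plane continuum. For invariant continua in the plane, indecomposability has been obtained under special hypotheses, such as homoclinic points of diffeomorphisms \cite{Ba}, rotation intervals \cite{BG} and continuum-wise expansiveness \cite{Ka96}. See also \cite{ABS} for attractors. These results leave the following problem.

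\medskip
\noindent{\bf Problem B.} Suppose that a homeomorphism of the plane has positive entropy on an invariant continuum $X$, and that $X$ has finitely many complementary domains or is the boundary of a domain. Must $X$ contain an indecomposable continuum?
\medskip

In this paper we answer both problems in the affirmative (Corollaries 3.7 and 4.6). We know of no earlier answer to either of them. The starting point is Kato's freely tracing property \cite{Ka}: independence lets the dynamics put a finite tuple into every order, and this can be played against an order coming from the space. A surface has no order. However, each of our two situations produces an invariant conformal structure on the surface marked at four points, and this structure cannot be symmetric under all permutations of the points.

Our main result is Theorem 3.3, a version of Zimmer's theorem for homeomorphisms of surfaces. Its proof uses three further known ideas. The braid cocycle on a configuration space was used by Gambaudo and Ghys \cite{GG}. The rigidity of cocycles of Kazhdan groups is due to Adams and Spatzier \cite{AS} and Jolissaint \cite{Jo}. Relatively independent products were used as a source of chaotic tuples by Blanchard, Glasner, Kolyada and Maass \cite{BGKM}. We do not solve the problem on torsion-free groups in the absence of an invariant measure, and we do not prove that Kazhdan groups act through finite groups. These questions are stated at the end.

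\section{Definitions and notations}

Surfaces are compact and connected. They may have boundary and may be nonorientable. Groups are countable and discrete unless they are full homeomorphism groups or Lie groups. Measures are Borel probability measures. An action on a surface is \emph{area-preserving} if it preserves some measure of full support.

A group $\Gamma$ is a \emph{Kazhdan group} if there are a finite set $E\subset\Gamma$ and $\epsilon>0$ with the following property: every unitary representation with a unit vector which is moved less than $\epsilon$ by each element of $E$ has a nonzero invariant vector. Kazhdan groups are finitely generated. Their quotients and their subgroups of finite index are Kazhdan groups (see \cite{BHV}).

A group $H$ has the \emph{Haagerup property} if there are positive definite functions $\phi_n$ on $H$ which vanish at infinity, satisfy $\phi_n(1)=1$, and converge to $1$ pointwise. Free groups and fundamental groups of closed orientable surfaces have this property (see \cite{CCJJV}).

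Let $\Gamma$ act on a standard probability space $(Y,\nu)$ preserving $\nu$. The action has \emph{discrete spectrum} if $L^2(\nu)$ is the closed span of finite-dimensional invariant subspaces. Equivalently, every orbit in $L^2(\nu)$ is precompact. This property passes to factors. A \emph{cocycle} into a group $H$ is a measurable map $c:\Gamma\times Y\to H$ such that
$$c(gg',y)=c(g,g'y)\,c(g',y)\quad\mbox{a.e.}$$
It is a \emph{coboundary} if $c(g,y)=b(gy)b(y)^{-1}$ a.e.\ for some measurable $b:Y\to H$.

A \emph{continuum} is a compact connected metric space. A nondegenerate continuum is \emph{indecomposable} if no two proper subcontinua cover it. Two points of an indecomposable continuum lie in the same \emph{composant} if some proper subcontinuum contains both.

For a compact metric space $S$, put
$$F_4(S)=\{\x=(x_1,x_2,x_3,x_4)\in S^4~|~x_i\neq x_j\mbox{ for }i\neq j\}.$$
The symmetric group $\Sym$ acts on $F_4(S)$ by $(\tau\x)_{\tau(i)}=x_i$. A group $\Gamma$ acting on $S$ by homeomorphisms acts diagonally on $F_4(S)$, and the two actions commute.

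We say that a measure on $F_4(S)$ is \emph{freely permuted} if it is invariant under $\Gamma\times\Sym$ and ergodic under $\Gamma$ alone. Similarly, a nonempty closed subset of $F_4(S)$ is \emph{freely permuted} if it is invariant under $\Gamma\times\Sym$ and has a dense $\Gamma$-orbit.

\medskip
Example 1. (1) Four points of a circle split in exactly one way into two pairs which separate each other. Homeomorphisms respect this splitting. Hence an action on the circle has no freely permuted measure or set.

(2) For a hyperbolic automorphism of the torus, the fourth power of Lebesgue measure is freely permuted.
\medskip

The \emph{cross-ratio} of four distinct points of the Riemann sphere is
$$\lambda=\frac{(x_1-x_3)(x_2-x_4)}{(x_2-x_3)(x_1-x_4)}\in\C\setminus\{0,1\}.$$
The transpositions $(12)$ and $(23)$ change $\lambda$ into $1/\lambda$ and $1-\lambda$. The equations $\lambda=1/\lambda=1-\lambda$ have no solution. Therefore
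\begin{equation}\label{cr}
\mbox{no cross-ratio is unchanged by all permutations of the points.}
\end{equation}

Now let $S$ be a closed oriented surface, and let $\mathrm{Homeo}_0(S)$ be the group of homeomorphisms isotopic to the identity. Fix $(p_1,p_2,p_3,p_4)\in F_4(S)$. Evaluation at this tuple maps $\mathrm{Homeo}_0(S)$ onto $F_4(S)$ and has continuous local sections. So we can fix a Borel map
\begin{equation}\label{section}
F_4(S)\ni\x\mapsto h_{\x}\in \mathrm{Homeo}_0(S),\qquad h_{\x}(p_i)=x_i\quad(1\leq i\leq4).
\end{equation}
Let $B$ be the group of mapping classes of $S$ with the marked set $\{p_1,\dots,p_4\}$ which become trivial when the marked points are forgotten. Let $P$ be the kernel of the natural map $B\to\Sym$.

\begin{prop}\label{braid}
Let $S$ be a closed oriented surface.
\begin{enumerate}
\item $P$ has a finite normal series whose successive quotients are torsion-free groups with the Haagerup property.
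\item No subgroup of $B$ is mapped isomorphically onto $\Sym$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $M_j$ be the pure mapping class group of $S$ with the marked points $p_1,\dots,p_j$. Then $P$ is the kernel of the composition of the forgetful maps
$$M_4\to M_3\to M_2\to M_1\to M_0.$$
If $\chi(S)-j<0$, the kernel of $M_{j+1}\to M_j$ is $\pi_1(S\setminus\{p_1,\dots,p_j\})$, by the Birman exact sequence \cite[Theorem 4.6]{FM}. This is a free group or the fundamental group of a closed orientable surface. The remaining cases are the sphere with $j\leq2$ and the torus with $j=0$. In these cases the kernel is trivial \cite[Chapter 2]{FM}.

(2) Suppose that there is such a subgroup. By the Nielsen realization theorem (\cite{Ke}, \cite[Theorem 7.2]{FM}), it is realized by a group of automorphisms of some complex structure on $S$. These automorphisms are isotopic to the identity of $S$, and they induce all permutations of $p_1,\dots,p_4$. If the genus is at least $2$, an automorphism isotopic to the identity is the identity. If the genus is $1$, it is a translation, so the group is abelian. Both conclusions are impossible. If the genus is $0$, the automorphisms are M\"obius transformations and preserve cross-ratios. This contradicts (\ref{cr}).
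\end{proof}

\section{Kazhdan groups of surface homeomorphisms and freely permuted measures}

An ergodic measure-preserving action is \emph{distal} if it is obtained from the action on one point by a transfinite sequence of compact extensions and inverse limits. We use this notion only through two known theorems. The first is the structure theorem of Furstenberg and Zimmer.

\begin{thm}[{see \cite[Chapters 9 and 10]{Gl}}]\label{FZ}
Every ergodic measure-preserving action of a countable group on a standard probability space $(S,\mu)$ is a relatively weakly mixing extension of a distal factor $(Y,\eta)$. In particular, if $\mu=\int\mu_y\,d\eta(y)$ is the disintegration over $Y$, then for every $k\geq1$ the measure
$$\mu^{(k)}=\int\mu_y^{\otimes k}\,d\eta(y)$$
on $S^k$ is invariant and ergodic.
\end{thm}

The second is due to Chifan and Peterson. A proof was published by Ibarluc\'ia and Tsankov.

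\begin{thm}[\cite{IT}]\label{CP}
Every ergodic distal action of a Kazhdan group has discrete spectrum.
\end{thm}

The following is the main theorem of this paper.

\begin{thm}\label{main}
Let a Kazhdan group $\Gamma$ act on a compact surface $S$ by homeomorphisms. Suppose that some subgroup of finite index acts by homeomorphisms isotopic to the identity. Then for every ergodic invariant measure $\mu$, the action of $\Gamma$ on $(S,\mu)$ has discrete spectrum.
\end{thm}

The hypothesis on isotopy holds automatically for the sphere, the disc and the annulus, since they have only finitely many isotopy classes of homeomorphisms. It also holds for the torus, since $GL_2(\Z)$ is virtually free and hence has no infinite Kazhdan subgroup.

\medskip
Example 2. The linear action of $SL_n(\Z)$ on the $n$-torus $(n\geq2)$ is weakly mixing for Lebesgue measure. The case $n=2$ shows that Theorem \ref{main} needs a hypothesis on the group. The group $SL_3(\Z)$ is a Kazhdan group, so the case $n=3$ shows that the theorem fails in dimension three.
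\medskip

We need two lemmas. The first is known in substance (cf.\ \cite{AS,Jo}). We give a proof, because it is essential here that no integrability of the cocycle is required.

\begin{lem}\label{cocycle}
Let a Kazhdan group $\Gamma$ act ergodically on $(Y,\nu)$ preserving $\nu$. Let $H$ be a group with a finite normal series whose successive quotients are torsion-free and have the Haagerup property. Then every cocycle $c:\Gamma\times Y\to H$ is a coboundary.
\end{lem}

\begin{proof}
First suppose that $H$ itself is torsion-free and has the Haagerup property. Take $\phi_n$ as in Section 2. Write $\phi_n(h)=\langle\pi_n(h)\xi_n,\xi_n\rangle$, where $\pi_n$ is a unitary representation on a Hilbert space $\mathcal H_n$ with a cyclic unit vector $\xi_n$. The formula
$$(U_n(\gamma)\zeta)(\gamma y)=\pi_n(c(\gamma,y))\,\zeta(y)$$
defines a unitary representation of $\Gamma$ on $L^2(Y,\mathcal H_n)$. Regard $\xi_n$ as a constant function. For each $\gamma\in\Gamma$, bounded convergence gives
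$$\langle U_n(\gamma)\xi_n,\xi_n\rangle=\int\phi_n(c(\gamma,y))\,d\nu(y)\longrightarrow1 .$$
Since $\Gamma$ is a Kazhdan group, some $U_n$ has a nonzero invariant vector $\zeta$. Thus
$$\zeta(\gamma y)=\pi_n(c(\gamma,y))\,\zeta(y)\quad\mbox{a.e.}$$
By ergodicity, $\zeta(y)\neq0$ for almost every $y$.

For such $y$, consider the function $h\mapsto|\langle\zeta(y),\pi_n(h)\xi_n\rangle|$ on $H$. It is not identically zero, because $\xi_n$ is cyclic. It vanishes at infinity, because $\phi_n$ does and $\zeta(y)$ is a limit of linear combinations of translates of $\xi_n$. Hence it attains its maximum on a nonempty finite set $M(y)\subset H$. The map $M$ is measurable, and
$$M(\gamma y)=c(\gamma,y)M(y).$$

Since $H$ is torsion-free, it acts freely by left translations on the countable set of its nonempty finite subsets. Choose one representative in each orbit. Then $M(y)=b(y)M_0(y)$ for a unique $b(y)\in H$ and a unique representative $M_0(y)$. We have $M_0(\gamma y)=M_0(y)$, and so $b(\gamma y)=c(\gamma,y)b(y)$. Thus $c$ is a coboundary.

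In the general case we use induction on the length of the series. Let $N$ be the term which follows $H$. The image of $c$ in $H/N$ is a coboundary by the first case. Lifting the corresponding function to $H$, we get a measurable $b:Y\to H$ such that the cocycle $b(\gamma y)^{-1}c(\gamma,y)b(y)$ takes values in $N$. By induction this cocycle is a coboundary, and hence so is $c$.
\end{proof}

The next lemma is the key step. It says that a Kazhdan group on a surface behaves like a group on the circle in Example 1.

\begin{lem}\label{key}
Let $S$ be a closed oriented surface, and let a Kazhdan group $\Gamma$ act on $S$ by homeomorphisms isotopic to the identity. Then there is no freely permuted measure on $F_4(S)$.
\end{lem}

\begin{proof}
Suppose that $\nu$ is such a measure. For $g=(\gamma,\tau)\in\Gamma\times\Sym$ and $\x\in F_4(S)$, consider the homeomorphism
$$h_{g\x}^{-1}\circ\gamma\circ h_{\x}\in \mathrm{Homeo}_0(S),$$
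where $h_{\x}$ is as in (\ref{section}). It sends $p_i$ to $p_{\tau(i)}$. Let $c(g,\x)\in B$ be its mapping class. Then $c$ is a Borel cocycle of $\Gamma\times\Sym$, and the image of $c(g,\x)$ in $\Sym$ is $\tau$. In particular, the restriction of $c$ to $\Gamma$ takes values in $P$.

By Proposition \ref{braid} (1) and Lemma \ref{cocycle}, there is a measurable $b:F_4(S)\to P$ such that $c(\gamma,\x)=b(\gamma\x)b(\x)^{-1}$ a.e.\ for all $\gamma\in\Gamma$. Put
$$c'(g,\x)=b(g\x)^{-1}c(g,\x)\,b(\x)\qquad(g\in\Gamma\times\Sym).$$
This is a cocycle, and it is trivial on $\Gamma$. Since $\gamma\in\Gamma$ commutes with $\tau\in\Sym$, we have almost everywhere
$$c'(\tau,\gamma\x)=c'(\tau\gamma,\x)=c'(\gamma\tau,\x)=c'(\tau,\x).$$
The measure $\nu$ is ergodic under $\Gamma$. Hence $c'(\tau,\cdot)$ is almost everywhere equal to a constant $\rho(\tau)\in B$.

By the cocycle identity and the $\Sym$-invariance of $\nu$, the map $\rho:\Sym\to B$ is a homomorphism. Since $b$ takes values in $P$, the image of $\rho(\tau)$ in $\Sym$ is $\tau$. This contradicts Proposition \ref{braid} (2).
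\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First we reduce to the situation of Lemma \ref{key}. If $S$ has boundary, take its double. If the resulting surface is nonorientable, take its orientation cover and lift each homeomorphism to the unique orientation-preserving one. We obtain an action of $\Gamma$ on a closed orientable surface $\hat S$ and an equivariant finite-to-one surjection $\hat S\to S$. Homeomorphisms isotopic to the identity of $S$ give homeomorphisms isotopic to the identity of $\hat S$. Distributing $\mu$ equally over each fibre gives an invariant measure on $\hat S$, and almost all of its ergodic components project to $\mu$. Since discrete spectrum passes to factors, we may assume $S=\hat S$.

Let $\Gamma_0$ be the normal subgroup of elements acting by homeomorphisms isotopic to the identity. It has finite index, so it is a Kazhdan group. The measure $\mu$ is an average of finitely many $\Gamma_0$-ergodic measures. If each of them has discrete spectrum, then all $\Gamma_0$-orbits in $L^2(\mu)$ are precompact, and hence so are all $\Gamma$-orbits. Thus we may assume $\Gamma=\Gamma_0$.

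Take $Y$ and $\mu^{(k)}$ as in Theorem \ref{FZ}. The diagonal of $S\times S$ is invariant, so its $\mu^{(2)}$-measure is $0$ or $1$.

Suppose that it is $0$. The projection of $\mu^{(4)}$ to any two coordinates is $\mu^{(2)}$, so $\mu^{(4)}$ is carried by $F_4(S)$. It is ergodic under $\Gamma$, and it is $\Sym$-invariant by its definition. So it is freely permuted, which contradicts Lemma \ref{key}.

Hence the diagonal has measure $1$. Then almost every $\mu_y$ is a point mass, and $(S,\mu)$ is isomorphic to its distal factor $Y$. By Theorem \ref{CP}, the action has discrete spectrum.
\end{proof}

The passage from discrete spectrum to algebraic restrictions follows the smooth case \cite{Zi,FS}. We use Malcev's theorem that finitely generated linear groups are residually finite.

\begin{cor}\label{rf}
In the situation of Theorem \ref{main}, suppose that $\gamma\in\Gamma$ lies in every subgroup of finite index. Then $\gamma$ fixes every point of the support of every invariant measure.

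In particular, if the action is faithful and area-preserving, then $\Gamma$ is residually finite. This applies to every Kazhdan group of area-preserving homeomorphisms of the sphere, the disc, the annulus or the torus.
\end{cor}

\begin{proof}
By Malcev's theorem, $\gamma$ is trivial in every finite-dimensional unitary representation of $\Gamma$. By Theorem \ref{main}, it acts trivially on $L^2(\mu)$ for every ergodic invariant measure $\mu$. So the fixed point set of $\gamma$ has full measure for every ergodic invariant measure, and hence for every invariant measure. This set is closed, so it contains the supports.
\end{proof}

Now we answer Problem A.

\begin{cor}\label{A}
\begin{enumerate}
\item There is an infinite, finitely generated, torsion-free group all of whose area-preserving actions by homeomorphisms on compact surfaces are trivial.
\item There is a finitely presented torsion-free group which has no faithful area-preserving action by homeomorphisms on any compact surface.
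\end{enumerate}
\end{cor}

\begin{proof}
Passing from $S$ to $\hat S$ as above preserves the kernel of the action and the existence of an invariant measure of full support. So it suffices to consider closed orientable surfaces. Their mapping class groups are residually finite \cite{Gr}. Hence a group without proper subgroups of finite index can act only by homeomorphisms isotopic to the identity.

(1) A torsion-free cocompact lattice in $Sp(2,1)$ is a non-cyclic hyperbolic Kazhdan group (see \cite{BHV}). By Olshanskii \cite{Ol}, every non-cyclic torsion-free hyperbolic group has a non-abelian torsion-free quotient all of whose proper subgroups are cyclic. Let $\Gamma$ be such a quotient of the lattice. It is an infinite Kazhdan group. It has no proper subgroup of finite index, because a torsion-free virtually cyclic group is cyclic. By Corollary \ref{rf}, every element acts trivially.

(2) By Deligne \cite{De}, the preimage of $Sp_4(\Z)$ in the universal cover of $Sp_4(\R)$ is not residually finite. It is a Kazhdan group \cite[Section 1.7]{BHV}. Let $D$ be the preimage of the principal congruence subgroup of level $3$. Since $D$ has finite index, it also has these two properties. It is a central extension of a finitely presented torsion-free group by $\Z$, so it is finitely presented and torsion-free.

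By Bridson \cite{Br}, every finitely presented torsion-free group embeds in a finitely presented torsion-free group without proper subgroups of finite index. Let $\Lambda\supset D$ be such a group. In any action of $\Lambda$, the subgroup $D$ acts by homeomorphisms isotopic to the identity. If the action is area-preserving, then it is not faithful on $D$, by Corollary \ref{rf}.
\end{proof}

For lattices we obtain the following.

\begin{cor}\label{lattice}
Let $\Gamma$ be a lattice in a connected simple Lie group with finite centre and real rank at least $2$, for example a subgroup of finite index in $SL_n(\Z)$ with $n\geq3$. For every action of $\Gamma$ on a compact surface by homeomorphisms, every ergodic invariant measure has discrete spectrum. In particular, every weakly mixing invariant measure is a point mass.
\end{cor}

\begin{proof}
The group $\Gamma$ is a Kazhdan group \cite{BHV}, and its image in the mapping class group of $\hat S$ is finite \cite{FMa}. Apply Theorem \ref{main} to $\hat S$ and pass to the factor $S$.
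\end{proof}

\section{Topological entropy on invariant plane continua and freely permuted sets}

In this section we study Problem B. Here the group is generated by a single homeomorphism. The freely permuted tuples come from entropy, as in \cite{Ka}, and the invariant cross-ratio comes from the complementary domains of a continuum.

Let $f$ be a map of a compact metric space $X$, and let $h(f)$ be its topological entropy. A tuple $(x_1,\dots,x_m)$ is an \emph{IE-tuple} if, for any neighborhoods $A_i$ of $x_i$, there is a set $I$ of natural numbers with positive density such that $\bigcap_{j\in J}f^{-j}(A_{\sigma(j)})\neq\emptyset$ for all finite $J\subset I$ and all $\sigma:J\to\{1,\dots,m\}$. We use the following results of Kerr and Li.

\begin{thm}[{\cite[Proposition 3.9 and Theorem 3.18]{KL}}]\label{KL}
The IE-tuples of length $m$ form a closed invariant subset of $X^m$. If $h(f)>0$, then there is a Cantor set $Z\subset X$ with the following properties.
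\begin{enumerate}
\item All finite tuples of points of $Z$ are IE-tuples.
\item If $y_1,\dots,y_k\in Z$ are distinct and $z_1,\dots,z_k\in Z$, then
$$\liminf_{n\to\infty}\max_{1\leq i\leq k}d(f^n(y_i),z_i)=0.$$
\end{enumerate}
\end{thm}

Let $X$ be a continuum in the sphere $S^2$. A \emph{complementary domain} of $X$ is a component of $S^2\setminus X$. A point of $X$ is \emph{buried} if it is on the boundary of no complementary domain.

\begin{thm}\label{plane}
Let $f$ be a homeomorphism of $S^2$, and let $X$ be a continuum with $f(X)=X$ and $h(f|X)>0$. Suppose that $X$ has at most countably many buried points. Then $X$ contains an indecomposable continuum $H$. Moreover, $f|X$ has an IE-tuple consisting of three points in three different composants of $H$.
\end{thm}

Example 3. The cone over the full two-sided shift is a homeomorphism of the Cantor fan with positive entropy (see \cite[Example 2]{Ka}). The Cantor fan embeds in $S^2$ without buried points, and it contains no indecomposable continuum. So Theorem \ref{plane} needs the assumption that $f$ is defined on the sphere.
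\medskip

We prepare some notation. Let $\Delta$ be the group of maps $z\mapsto\pm z+2v$ $(v\in\Z^2)$ of $\R^2$. The quotient $\R^2/\Delta$ is a sphere. Identify it with $S^2$, preserving orientation, and let $q_0:\R^2\to S^2$ be the quotient map. The four classes of $\Z^2$ modulo $2$ are the fibres over the four branch points. We take these points as $p_1,\dots,p_4$.

A \emph{chart} for $\x\in F_4(X)$ is a map $q=h\circ q_0$, where $h$ is an orientation-preserving homeomorphism of $S^2$ which carries the set $\{p_1,\dots,p_4\}$ onto the set $\{x_1,\dots,x_4\}$. Thus $q$ is a universal cover of the orbifold with four cone points $x_i$ of order $2$. A \emph{face} of $q$ is a component of $\R^2\setminus q^{-1}(X)$. The group $\Delta$ permutes the faces. Since the branch points lie in $X$, every complementary domain is the image of a face.

If $q$ and $q'$ are charts for $\x$, then $q'=q\circ\varphi$ for an orientation-preserving homeomorphism $\varphi$ of $\R^2$ which normalizes $\Delta$. Hence there is $A\in SL_2(\Z)$ such that $\varphi(z+2v)=\varphi(z)+2Av$ for all $v\in\Z^2$. The map $\varphi$ conjugates the half-turn about $a\in\Z^2$ to the half-turn about $\varphi(a)$. The half-turns about $0$ and $a$ compose to the translation by $2a$. Therefore, putting $T(z)=Az+\varphi(0)$, we have
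\begin{equation}\label{change}
\varphi=T\mbox{ on }\Z^2,\qquad \varphi-T\mbox{ is bounded on }\R^2 .
\end{equation}
Also, $\varphi$ maps the faces of $q'$ onto the faces of $q$.

We say that a tuple $\x\in F_4(X)$ is
\begin{itemize}
\item \emph{bounded} if the faces of a chart have uniformly bounded diameters;
\item \emph{cofacial} if it belongs to the closure of $\bigcup_\Omega\Omega^4$, where $\Omega$ runs over the complementary domains;
\item \emph{$ij$-joined} $(i\neq j)$ if some subcontinuum of $X$ contains $x_i$ and $x_j$ and misses the other two points.
\end{itemize}
By (\ref{change}), boundedness does not depend on the chart.

\begin{lem}\label{joined}
A cofacial tuple which is $12$-joined and $13$-joined is bounded.
\end{lem}

\begin{proof}
Let $K\subset X$ be a continuum which contains $x_1,x_2$ and misses $x_3,x_4$. Take open discs about $x_3$ and $x_4$ which miss $K$. Some complementary domain of $X$ meets both discs. Hence there is an arc $\alpha$ from $x_3$ to $x_4$ in $S^2\setminus K$. Arcs in $S^2$ are tame, so there is a chart $q$ with $q([0,1]\times\{0\})=\alpha$. Then $q^{-1}(\alpha)=\R\times2\Z$, and the points over $x_1$ and $x_2$ are the lattice points with odd second coordinate.

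We claim that no face contains a path $\sigma$ which crosses a strip $\Sigma=\R\times[2j,2j+2]$ from one side to the other. Suppose that there is such a path. The compact set $q(\sigma)\cup\alpha$ misses the continuum $K$. So its complement contains an arc $\beta$ from $x_1$ to $x_2$. Lift $\beta$ starting at a lattice point $a$ on the middle line of $\Sigma$. The lift stays in the interior of $\Sigma$, so it ends at a lattice point $b\neq a$ of the middle line. Together with its image under the half-turn about $b$, it forms a path in $\Sigma$ from $a$ to $a+2(b-a)$. The translates of this path by the multiples of $2(b-a)$ form a curve in $q^{-1}(\beta)$ which joins the two ends of $\Sigma$. This curve meets $\sigma$. This is a contradiction, because $\beta$ misses $q(\sigma)$.

Put $e=(1,0)$. By the claim, $|\det(e,z-w)|\leq4$ whenever $z$ and $w$ lie in one face. Modulo $2$, the vector $e$ is the difference of the classes over $x_1$ and $x_2$. By (\ref{change}), every chart has a vector $e_{12}\in\Z^2$ with the following properties: modulo $2$ it is the difference of the classes over $x_1$ and $x_2$, and $\det(e_{12},z-w)$ is uniformly bounded for $z,w$ in one face.

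In the same way we obtain a vector $e_{13}$ for the same chart. The vectors $e_{12}$ and $e_{13}$ are nonzero and distinct modulo $2$, so they are linearly independent. Hence the faces have uniformly bounded diameters.
\end{proof}

Let $\mathcal B\subset F_4(X)$ be the set of bounded cofacial tuples. It is invariant under $\Sym$ and under every orientation-preserving homeomorphism of $S^2$ which preserves $X$.

\begin{lem}\label{ratio}
The set $\mathcal B$ is Borel, and there is a Borel function $\lambda:\mathcal B\to\C\setminus\{0,1\}$ with countably many values such that
\begin{enumerate}
\item $\lambda(f\x)=\lambda(\x)$ for every orientation-preserving homeomorphism $f$ of $S^2$ with $f(X)=X$, and
\item $\lambda((12)\x)=1/\lambda(\x)$ and $\lambda((23)\x)=1-\lambda(\x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q$ be a chart for $\x\in\mathcal B$. Call two distinct points $a,b\in\Z^2$ \emph{adjacent} if, for every $\epsilon>0$, some face meets the open $\epsilon$-discs about both $a$ and $b$. Put
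$$V(q)=\{b-a~|~a\mbox{ and }b\mbox{ are adjacent}\}.$$
This set is finite, because $\x$ is bounded.

We show that $V(q)$ spans $\R^2$. Since $\x$ is cofacial, there are faces $O_n$ and points $a_{i,n}\in q^{-1}(x_i)$ such that $d(a_{i,n},O_n)\to0$ for $1\leq i\leq4$. After translations by $2\Z^2$, we may assume that $a_{1,n}$ does not depend on $n$. The faces have uniformly bounded diameters. So, after passing to a subsequence, each $a_{i,n}=a_i$ is independent of $n$. Then $a_2-a_1$ and $a_3-a_1$ belong to $V(q)$. They are nonzero and distinct modulo $2$, hence independent.

It follows that
$$Q_q(u)=\sum_{v\in V(q)}\det(u,v)^2$$
is a positive definite quadratic form on $\R^2$. Together with the standard orientation, it defines a $\Delta$-invariant complex structure on $\R^2$. This makes $\R^2/\Delta$ a Riemann sphere. Let $\lambda(\x)$ be the cross-ratio of its four points $q^{-1}(x_1),\dots,q^{-1}(x_4)$, in this order.

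Let $q'=q\circ\varphi$ be another chart, and take $A$ and $T$ as in (\ref{change}). Then $V(q)=AV(q')$, and so $Q_q(Au)=Q_{q'}(u)$. Thus $T$ is an isomorphism from the complex structure of $q'$ to that of $q$. It normalizes $\Delta$ and maps $q'^{-1}(x_i)$ onto $q^{-1}(x_i)$. Hence $\lambda(\x)$ does not depend on the chart.

If $f$ is as in (1), then $f\circ q$ is a chart for $f\x$. It has the same faces as $q$, and $(f\circ q)^{-1}(f(x_i))=q^{-1}(x_i)$. This proves (1). The map $q$ is also a chart for every $\tau\x$, which proves (2).

Finally we check measurability. For $z,w\in\R^2$, the set of homeomorphisms $h$ such that some path from $z$ to $w$ misses $(h\circ q_0)^{-1}(X)$ is open. Use the charts $q_{\x}=h_{\x}\circ q_0$ given by (\ref{section}). Then the set of $\x$ for which $z$ and $w$ lie in one face of $q_{\x}$ is Borel. Faces are open, so boundedness of $\x$ and adjacency of two given lattice points are expressed by countably many such conditions with $z,w\in\Q^2$. Cofaciality is a closed condition. Hence $\mathcal B$ is Borel, and $\x\mapsto V(q_{\x})$ is a Borel map from $\mathcal B$ to the countable set of finite subsets of $\Z^2$. The number $\lambda(\x)$ is determined by $V(q_{\x})$.
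\end{proof}

The next lemma is the topological counterpart of Lemma \ref{key}.

\begin{lem}\label{key2}
Let $f$ be an orientation-preserving homeomorphism of $S^2$ with $f(X)=X$. Let $W\subset F_4(X)$ be a freely permuted set for the group generated by $f$, and suppose that all tuples in $W$ are cofacial. Then some $\x\in W$ is not $ij$-joined for any $i\neq j$.
\end{lem}

\begin{proof}
The space $W$ is Polish and has a dense orbit. By the topological zero-one law \cite[Theorem 8.46]{Kec}, every $f$-invariant Borel subset of $W$ is meager or comeager.

Let $L_{ij}$ be the set of $ij$-joined tuples in $W$. For each $n$, consider the tuples for which some subcontinuum of $X$ contains $x_i,x_j$ and has distance at least $1/n$ from the other two points. They form a closed set, by compactness of the hyperspace of subcontinua. Hence $L_{ij}$ is an $F_\sigma$-set. It is $f$-invariant, and $\Sym$ permutes the six sets $L_{ij}$ transitively. So they are all meager or all comeager.

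Suppose that they are comeager. By Lemma \ref{joined}, $W\cap\mathcal B$ is comeager in $W$. By Lemma \ref{ratio}, it is divided into countably many $f$-invariant Borel level sets of $\lambda$. Hence one level set $E=\{\x\in W\cap\mathcal B~|~\lambda(\x)=\lambda_0\}$ is comeager. Take $\x\in\bigcap_{\tau\in\Sym}\tau E$. Lemma \ref{ratio} (2) gives $\lambda_0=1/\lambda_0=1-\lambda_0$, which is impossible.

Therefore all the sets $L_{ij}$ are meager, and they do not cover $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
The map $f^2|X$ has positive entropy, and its IE-tuples are IE-tuples of $f|X$. So we may assume that $f$ preserves orientation.

Let $Z\subset X$ be as in Theorem \ref{KL}. There are only countably many complementary domains and countably many buried points. Hence four distinct points $y_1,\dots,y_4$ of $Z$ lie on the boundary of one complementary domain. The tuple $\y=(y_1,\dots,y_4)$ is a cofacial IE-tuple.

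Let $\omega(\y)\subset X^4$ be its $\omega$-limit set, and put $W=\omega(\y)\cap F_4(X)$. By Theorem \ref{KL} (2), we have $\tau\y\in\omega(\y)$ for all $\tau\in\Sym$. In particular $\y\in W$, and its orbit is dense in $W$. Also,
$$\tau\,\omega(\y)=\omega(\tau\y)\subset\omega(\y).$$
Hence $W$ is freely permuted. The cofacial IE-tuples form a closed invariant set, so every element of $W$ is a cofacial IE-tuple.

Take $\x\in W$ as in Lemma \ref{key2}. Then every subcontinuum of $X$ which contains two of the points $x_1,\dots,x_4$ contains at least three of them. The family of subcontinua of $X$ containing at least two of the four points is nonempty, and it is closed under intersections of chains. Let $H$ be a minimal member. Then $H$ contains three of the points, say $x_1,x_2,x_3$, and no proper subcontinuum of $H$ contains two of them.

If $H$ were the union of two proper subcontinua, one of these would contain two of the three points. So $H$ is indecomposable. The IE-tuple $(x_1,x_2,x_3)$ has its points in three different composants of $H$.
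\end{proof}

Now we answer Problem B.

\begin{cor}\label{B}
Let $f$ be a homeomorphism of the plane or the sphere, and let $X$ be a continuum with $f(X)=X$ and $h(f|X)>0$. Suppose that $X$ has finitely many complementary domains, or that $X$ is the boundary of a connected open set. Then $X$ contains an indecomposable continuum.
\end{cor}

\begin{proof}
A homeomorphism of the plane extends to the sphere. If $X$ has interior points, then it contains a copy of the Knaster continuum. Otherwise each of the two hypotheses implies that $X$ has no buried point, and Theorem \ref{plane} applies.
\end{proof}

Example 4. Let $X$ be a dendroid, such as the Cantor fan or the Lelek fan. Then $X$ contains no indecomposable continuum, and no copy of $X$ separates the plane. By Corollary \ref{B}, a homeomorphism of $X$ with positive entropy does not extend to a homeomorphism of the plane, however $X$ is embedded.
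\medskip

Our arguments leave the following questions unanswered. The proof of Theorem \ref{plane} needs cofacial tuples. Theorem \ref{main} does not exclude a faithful action whose ergodic components are inverse limits of finite actions, and it says nothing about actions without invariant measures.

\begin{ques}
If a homeomorphism of $S^2$ has positive entropy on an invariant continuum $X$ with uncountably many buried points, must $X$ contain an indecomposable continuum?
\end{ques}

\begin{ques}
Is every Kazhdan group of area-preserving homeomorphisms of $S^2$ finite? Can the groups of Corollary \ref{A} act faithfully on a compact surface by homeomorphisms if no invariant measure is required?
\end{ques}

\end{document}
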